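\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,fullpage,hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Question}[Theorem]{Question}
\newtheorem{Definition}{Definition}
\newtheorem{Remark}{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\OutIsom}{OutIsom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
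\newcommand{\C}{\mathbb{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\perf}{\mathrm{perf}}

\begin{document}

\title{On the \'etale fundamental group of the punctured Fargues--Fontaine curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the absolute form of Grothendieck's anabelian conjecture for Fargues--Fontaine curves over local fields from which at least one point has been removed. For the complete curve the statement is known to be false. Only the pro-$\ell$ part of the ramification at the punctures is needed, for a single prime $\ell\neq p$, and even its two-step nilpotent quotient suffices. One consequence is a Neukirch--Uchida theorem for $p$-adic fields: such a field $K$ is functorially determined by the cuspidally pro-$\ell$ fundamental group of the complement of the diagonal in $(\Spd K\times\Spd K)/\varphi^{\Z}$, and the outer automorphism group of this group is $\Aut(K)\times\Z/2\Z$. Another is that punctured curves distinguish all the untilts of $\F_q(\!(t^{1/p^\infty})\!)$.
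\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be a prime number, let $E\subset\overline{\Q}_p$ be a finite extension of $\Q_p$, and let $K$ be a non-archimedean local field of residue characteristic $p$. The characteristic of $K$ may be $0$ or $p$. We write $G_E$ and $G_K$ for the absolute Galois groups, and $F$ for the tilt of the completed algebraic closure of $K$. Fargues and Fontaine \cite{FF} attach to $F$ a curve $X$ over $\Q_p$, which we regard as an adic space. Its classical points are the untilts of $F$ of characteristic $0$, taken up to Frobenius. Put $X_E=X\otimes_{\Q_p}E$. The group $G_K$ acts on $X_E$ through $F$, and the quotient is the spatial diamond
$$
Z=X_E^{\lozenge}/\underline{G_K}=(\Spd K\times\Spd E)/\varphi^{\Z}.
$$
Here the product is taken over $\F_p$, and $\varphi$ is the Frobenius of the first factor.

One thinks of $Z$ as a curve over $K$ with geometric fibre $X_E$. If $K$ has characteristic $p$, it is the diamond of the Fargues--Fontaine curve of the completed perfection $\widehat K^{\perf}$. If $K$ is $p$-adic, it encodes the curve together with the Galois action used in $p$-adic Hodge theory.

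The strongest property of the \'etale topology of a hyperbolic curve over a number field is that it determines the curve. This was conjectured by Grothendieck and proved by Nakamura, Tamagawa and Mochizuki \cite{Nak90,Tam,Moc99}. The aim of this article is to prove the same for the Fargues--Fontaine curve.

\subsection{The \'etale topology of the complete curve}

Since $X$ is geometrically simply connected, one has
$$
\pi_1(Z)=\Gamma:=G_K\times G_E ;
$$
see \cite{FF} and \cite[Lecture 16]{SW}. Fargues \cite[Thm.~3.7]{Far} showed that the cohomology of a local system on the algebraic curve is the Galois cohomology of $E$ in degrees at most $2$. For torsion coefficients of order prime to $p$, Bartling \cite[Thm.~1.3(a)]{Bar} proved that the higher cohomology vanishes and that the algebraic and adic curves have the same cohomology.

Thus these invariants of the complete curve contain no more than the Galois groups. That is not enough to recover the fields, since there are non-isomorphic $p$-adic fields with isomorphic absolute Galois groups \cite{Yam,JR}. Joshi \cite{Jos} deduced that the absolute Grothendieck conjecture fails for complete Fargues--Fontaine curves. The information missing from $G_E$ is described by the following result, which we shall use.

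\begin{Theorem}[Mochizuki, {\cite[Thm.~4.2]{Moc97}}]\label{thm:moch}
Let $E,E'\subset\overline{\Q}_p$ be finite over $\Q_p$. An isomorphism $G_E\to G_{E'}$ which respects the ramification filtrations in the upper numbering is conjugation by an element $b\in G_{\Q_p}$ with $b(E)=E'$.
\end{Theorem}

\subsection{The results}

The situation changes as soon as one point is removed.

\begin{Definition}
A \emph{punctured curve} is given by $K$ and $E$ as above and a finite non-empty $G_K$-stable set $\Sigma$ of classical points of $X_E$. We denote it by
$$
\cU=(X_E-\Sigma)^{\lozenge}/\underline{G_K}\subset Z .
$$
For a second punctured curve $\cU'$, we write $\Isom(\cU,\cU')$ for the set of pairs of field isomorphisms $K\to K'$, $E\to E'$ such that the induced identification of $Z$ with $Z'$ carries $\cU$ to $\cU'$.
\end{Definition}

If $K$ has characteristic $p$, one may remove any finite non-empty set of classical points from the curve of $\widehat K^{\perf}$. If $K$ is $p$-adic, the only classical point of $X$ with finite Galois orbit is the point $\infty$ given by the untilt $\C_p$ \cite[Prop.~10.1.1]{FF}. In that case $\Sigma$ amounts to a non-empty subset of $\Spec(K\otimes_{\Q_p}E)$. Exchanging $K$ and $E$ then gives a \emph{transposed} curve $\cU^t$, which has the same fundamental group (see \S\ref{ss:punctures}).

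Fix a prime $\ell\ne p$. Let $\Delta$ be the maximal pro-$\ell$ quotient of the kernel of $\pi_1(\cU)\to\Gamma$, and let $\Pi$ be the corresponding quotient of $\pi_1(\cU)$:
$$
1\longrightarrow\Delta\longrightarrow\Pi\longrightarrow\Gamma\longrightarrow1 .
$$
We call $\Pi=\Pi(\cU)$ the \emph{cuspidally pro-$\ell$ fundamental group}. Let $\Delta_1=\Delta$ and $\Delta_{n+1}=\overline{[\Delta,\Delta_n]}$. We put $\Pi_n=\Pi/\Delta_n$ and $\Pi_\infty=\Pi$. The symbol $\OutIsom$ denotes isomorphisms of profinite groups modulo inner automorphisms. Here is the main result.

\begin{Theorem}\label{thm:main}
Let $\cU$ and $\cU'$ be punctured curves and let $3\le n\le\infty$. Then the natural map
$$
\Isom(\cU,\cU')\sqcup\Isom(\cU^t,\cU')\longrightarrow\OutIsom\bigl(\Pi_n(\cU),\Pi_n(\cU')\bigr)
$$
is bijective. The second set on the left is omitted if $K$ has characteristic $p$.
\end{Theorem}

The groups on the right carry no additional structure. In particular, no compatibility with the projections to $\Gamma$, with inertia groups or with filtrations is assumed.

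We single out two cases. First let $K=E$ be $p$-adic and let $\Sigma$ consist of the point given by $E\subset\C_p$. The resulting curve $\cU_K$ is the complement of the diagonal in $(\Spd K\times\Spd K)/\varphi^\Z$. It plays the role of the configuration space of two points on $\Spec K$, so that $\pi_1(\cU_K)$ is a pure braid group of $K$.

\begin{Corollary}\label{cor:braid}
Let $K$ and $K'$ be finite extensions of $\Q_p$.
\begin{enumerate}
\item[(a)] There is a natural bijection $\Isom(K,K')\times\Z/2\Z\simeq\OutIsom(\Pi(\cU_K),\Pi(\cU_{K'}))$. In particular, the profinite group $\Pi(\cU_K)$ determines $K$, and $\Out(\Pi(\cU_K))=\Aut(K)\times\Z/2\Z$.
\item[(b)] For an isomorphism $\alpha\colon G_K\to G_{K'}$ the following are equivalent: $\alpha$ comes from an isomorphism of fields; $\alpha\times\alpha$ lifts to an isomorphism $\pi_1(\cU_K)\to\pi_1(\cU_{K'})$; $\alpha\times\alpha$ lifts to an isomorphism $\Pi_3(\cU_K)\to\Pi_3(\cU_{K'})$.
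\end{enumerate}
\end{Corollary}

The bound $n\ge3$ is optimal, because every $\alpha\times\alpha$ lifts to $\Pi_2$ (Proposition \ref{prop:sharp}).

Next let $k$ be a perfectoid field of characteristic $0$ with tilt $\F_q(\!(t^{1/p^\infty})\!)$. It defines a point of the curve attached to $K=\F_q(\!(t)\!)$ and $E=\Q_p$. Let $\cU^k$ be the complement of this point. For fixed $q$, all such fields have the same Galois group and lie on the same curve.

\begin{Corollary}\label{cor:untilt}
For two such fields $k$ and $k'$, the set $\OutIsom(\Pi(\cU^k),\Pi(\cU^{k'}))$ is in natural bijection with the set of isomorphisms of topological fields $k\to k'$.
\end{Corollary}

For instance, $\Out(\Pi(\cU^k))=\Z_p^\times$ when $k$ is the completion of $\Q_p(\mu_{p^\infty})$.

\begin{Remark}
The analogue of Theorem \ref{thm:main} for ordinary hyperbolic curves over $p$-adic fields is false. Two curves with good reduction and the same special fibre have the same geometrically pro-$\ell$ fundamental group, and the results of \cite{Moc99} rely on the pro-$p$ part. What makes $\ell\neq p$ sufficient here is that each puncture splits in the tower of curves $X_L$, for $L/E$ finite, into points that come arbitrarily close to each other.
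\end{Remark}

\subsubsection{From the group to the fields}

Rational functions on $X_L$ with zeros and poles at the punctures have $\ell$-adic Kummer classes on finite covers of $\cU$. The residues of their cup products are the valuations of tame symbols. We show that the mere knowledge of which cup products vanish determines the punctures and the valuations of the functions at the punctures (Proposition \ref{prop:transport}). These valuations measure distances on the curve. If $\gamma$ lies in the inertia group of $L/E$ and $\pi$ is a uniformizer of $L$, the distance between a point $\sigma$ and its conjugate $\gamma\sigma$ is $|\gamma\pi-\pi|$. Hence $\Pi_3$ determines the ramification filtration of $G_E$, and Theorem \ref{thm:moch} applies. The field $K$ is then recovered from the stabilizers of the punctures.

Several ideas come from elsewhere. The formula for the valuations (Lemma \ref{lem:valuation}) is a variant of Colmez's computation of the valuations of Lubin--Tate periods \cite{Col}. The use of Kummer classes of units goes back to Nakamura \cite{Nak90}. That pro-$\ell$ monodromy measures the degeneration of an ordinary curve is shown in \cite{AMO}, and recovering valuations from vanishing symbols is in the spirit of Bogomolov's programme \cite{Bog}. Corollary \ref{cor:braid} has a topological precedent: Longoni and Salvatore \cite{LS} distinguish two homotopy equivalent lens spaces by their configuration spaces.

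\subsubsection{Rigidity}

It remains to see that an automorphism of $\Pi_n$ which is the identity on $\Gamma$ is inner. We argue along the lower central series of $\Delta$. One ingredient is a weight argument of the kind used in \cite{Nak94}. The other is that $G_E$ acts freely on the punctures at infinite level, so that local duality kills the relevant $H^1$.

\subsection{Overview of the contents}

Section \ref{s:coh} concerns a single curve. We describe its punctures in \S\ref{ss:punctures}, its cohomology in \S\ref{ss:residues} and its Kummer classes in \S\ref{ss:kummer}. The reconstruction of the punctures is in \S\ref{ss:cup}. Section \ref{s:iso} concerns isomorphisms. We treat the quotient $\Gamma$ in \S\S\ref{ss:reduction}--\ref{ss:base}, prove rigidity in \S\ref{ss:rigidity} and conclude in \S\ref{ss:end}. In \S\ref{ss:other} we discuss $\Pi_2$ and the full fundamental group.

\section{Some results concerning the cohomology of the punctured curve}\label{s:coh}

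We fix a punctured curve $\cU$. On valued extensions of $\Q_p$ we use the valuation $v$ with $v(p)=1$. The residue field of a classical point $\sigma$ is denoted by $C_\sigma$. It is algebraically closed, with value group $\Q$ and residue field $\overline{\F}_p$. A rational function on $X_L$ means one on the algebraic curve. Recall that $H^0(X_L,\cO)=L$ and that $\Pic(X_L)=\Z$, every classical point having degree $1$ (\cite[Thm.~6.5.2]{FF}, \cite[Prop.~II.2.7]{FS}).

\subsection{The punctures}\label{ss:punctures}

For $L/E$ finite, let $\Sigma_L\subset X_L$ be the preimage of $\Sigma$, and put $S=\varprojlim_L\Sigma_L$. This is a profinite $\Gamma$-set on which $G_E$ acts freely, with $S/G_L=\Sigma_L$.

A \emph{level} is an open subgroup $H=G_M\times G_L$ of $\Gamma$ such that $G_M$ fixes every point of $\Sigma_L$. Levels are cofinal among open subgroups. A level defines the finite \'etale cover
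$$
Z_H=(\Spd M\times\Spd L)/\varphi^\Z
$$
of $Z$, and we write $\cU_H$ for the preimage of $\cU$. The complement of $\cU_H$ is the disjoint union of the diamonds $D_\sigma=\Spd C_\sigma/\underline{G_M}$ for $\sigma\in\Sigma_L$. Since $\varphi$ acts properly discontinuously, a neighbourhood of $D_\sigma$ is identified with an open subset of $\Spd M\times\Spd L$, and $D_\sigma$ becomes a section of the first projection.

Thus $D_\sigma=\Spd k_\sigma$, where $k_\sigma=M$ if $K$ is $p$-adic, and $k_\sigma$ is an untilt of $\widehat M^{\perf}$ otherwise. In both cases $k_\sigma$ is a complete valued field with Galois group $G_M$, with finite residue field, and with value group isomorphic to $\Z$ or $\Z[1/p]$.

\begin{Lemma}\label{lem:dense}
For $\sigma\in\Sigma_L$, the algebraic closure of $\Q_p$ is dense in $C_\sigma$.
\end{Lemma}

The finiteness of the orbit matters here: for arbitrary classical points the statement fails \cite{KT}.

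\begin{proof}
Only the case of characteristic $p$ needs an argument. Write $k_\sigma^\flat=\F_q(\!(t^{1/p^\infty})\!)$ and $\tau_n=(t^{1/p^n})^\sharp$. The ring $W(\F_q)[\tau_0,\tau_1,\dots]$ is dense in $\cO_{k_\sigma}$, so it suffices to approximate each $\tau_m$ by algebraic elements. After replacing $t$ by a $p$-power root, we have $\tau_0^{h}=pu$ for an integer $h\ge1$ and a unit $u$.

Given $N\ge1$, choose $n\ge m$ and $Q\in W(\F_q)[T]$ with $u\equiv Q(\tau_n)\bmod p^N$. By Weierstrass preparation, $T^{hp^n}-pQ(T)$ is a unit of $W(\F_q)[[T]]$ times an Eisenstein polynomial $P$ of degree $hp^n$. We have $v(P(\tau_n))\ge N+1$, and the roots of $P$ have the same valuation $1/hp^n$ as $\tau_n$. Hence some root $z$ satisfies $v(z/\tau_n-1)\ge N/hp^n$. The binomial formula gives
$$
v\bigl(z^{p^{n-m}}/\tau_m-1\bigr)\ \ge\ \min_{i\ge0}\Bigl(i+\frac{N}{hp^{m+i}}\Bigr),
$$
and the right-hand side tends to infinity with $N$.
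\end{proof}

A point of $S$ is a point $\sigma\in\Sigma$ together with an $E$-embedding $\overline{\Q}_p\to C_\sigma$. By the lemma, this embedding extends to an isomorphism $\C_p\simeq C_\sigma$. After tilting, we may therefore view each $s\in S$ as an isomorphism of topological fields
$$
s\colon\C_p^\flat\xrightarrow{\ \sim\ }F,\qquad\text{taken up to powers of Frobenius.}
$$
In these terms $(g,h)\in\Gamma$ acts by $s\mapsto gsh^{-1}$.

Finally suppose that $K$ is $p$-adic. Then $\Sigma$ defines an open and closed subset of $\Spd K\times_{\Spd\Q_p}\Spd E$. Let $\Omega\subset\Spd K\times\Spd E$ be the complement of all its translates by $\varphi^\Z$. A finite \'etale cover of $\cU$ is a finite \'etale cover of $\Omega$ which is equivariant for the first partial Frobenius. The product of the two partial Frobenii is the absolute Frobenius, which acts trivially on the topological space and canonically trivially on finite \'etale covers. So we may use the second partial Frobenius instead. This gives an isomorphism $\pi_1(\cU)\simeq\pi_1(\cU^t)$ lying over the exchange of the factors of $\Gamma$.

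\subsection{Residues}\label{ss:residues}

Let $\Lambda=\Z/\ell^k\Z$. The sheaf $\Lambda(1)$ is always the pullback of $\mu_{\ell^k}$ from $\Spd E$. Thus $\Gamma$ acts on it through the cyclotomic character $\chi$ of $G_E$.

\begin{Proposition}\label{prop:gysin}
For every level $H=G_M\times G_L$, the diamond $\cU_H$ is connected and there is an exact sequence
$$
\cdots\to H^i(H,\Lambda(m))\to H^i(\cU_H,\Lambda(m))\xrightarrow{(\partial_\sigma)}\bigoplus_{\sigma\in\Sigma_L}H^{i-1}(k_\sigma,\Lambda(m-1))\to H^{i+1}(H,\Lambda(m))\to\cdots
$$
compatible with change of level and with the action of $\Gamma$. For $i=m=1$ the residues $\partial_\sigma$ can be computed after pullback to $X_L-\Sigma_L$. There the residue of the Kummer class of a rational function is its order of vanishing, and the residues of any class have sum zero.
\end{Proposition}

\begin{proof}
We have $X_L^\lozenge=\varprojlim_MZ_{G_M\times G_L}$. By \cite[Lemma 15.6, Prop.~14.9]{Sch} and the theorems of Fargues and Bartling recalled in the introduction,
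$$
\varinjlim_HH^i(Z_H,\Lambda)=\varinjlim_LH^i(X_L,\Lambda)=\varinjlim_LH^i(G_L,\Lambda).
$$
This is $\Lambda$ for $i=0$ and zero otherwise. The Hochschild--Serre spectral sequence gives $H^i(Z_H,\Lambda(m))=H^i(H,\Lambda(m))$.

Let $\iota\colon D_\sigma\to Z_H$ be the inclusion. The projection $\mathrm{pr}\colon\Spd M\times\Spd L\to\Spd M$ is $\ell$-cohomologically smooth of dimension $1$. So $R\mathrm{pr}^!\Lambda$ is an invertible sheaf placed in degree $-2$, and its formation commutes with base change \cite[Prop.~24.5, Prop.~23.12]{Sch}. As $D_\sigma$ is a section, $R\iota^!R\mathrm{pr}^!\Lambda=\Lambda$. It follows that $R\iota^!\Lambda(1)$ is an invertible sheaf placed in degree $2$, and that its formation commutes with pullback to $X_L$.

Its geometric stalk $H^2_\sigma(X_L,\Lambda(1))$ contains the boundary of the Kummer class of a local parameter at $\sigma$. This element does not depend on the parameter, because units of the local ring are $\ell^k$-th powers. Hence it is $G_M$-invariant. Up to sign, its image in $H^2(X_L,\Lambda(1))$ is $c_1(\cO(1))$, which has order $\ell^k$ since $\Pic(X_L)=\Z$. So it is a generator, and we obtain a canonical isomorphism $R\iota^!\Lambda(1)\simeq\Lambda[-2]$. All the assertions now follow from the localization sequences for $\cU_H\subset Z_H$ and $X_L-\Sigma_L\subset X_L$.
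\end{proof}

We shall use two standard facts. The map $H^i(\pi_1(\cU_H),\Lambda(m))\to H^i(\cU_H,\Lambda(m))$ is bijective for $i=1$ and injective for $i=2$. Moreover, the kernel of $\pi_1(\cU)\to\Pi$ has no non-trivial pro-$\ell$ quotient, so inflation along the quotient by this kernel is also bijective on $H^1$ and injective on $H^2$.

\begin{Corollary}\label{cor:free}
The group $\Delta$ is a free pro-$\ell$ group, and the residues give a $\Gamma$-equivariant isomorphism $\Delta/\Delta_2\simeq\Z_\ell[[S]](1)$.
\end{Corollary}

\begin{proof}
Take the colimit over all levels in Proposition \ref{prop:gysin}. We find that $H^1(\Delta,\Lambda(1))$ is the module of continuous functions $S\to\Lambda$, and that $H^2(\Delta,\F_\ell)=0$. A pro-$\ell$ group with this last property is free \cite[I.4.2]{Ser}.
\end{proof}

All groups in Proposition \ref{prop:gysin} are finite. We may therefore pass to the limit over $k$ and invert $\ell$ without losing exactness. Put
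$$
V=\varinjlim_HH^1(\cU_H,\Q_\ell(1)),\qquad W=\varinjlim_HH^2(\cU_H,\Q_\ell(2)),\qquad V_L=V^{G_L}=\varinjlim_MH^1(\cU_{G_M\times G_L},\Q_\ell(1)).
$$
The cup product $V\times V\to W$ is alternating. Let $e\in V$ be the Kummer class of $p$. By Kummer theory, $H^1(k_\sigma,\Q_\ell(1))$ is one-dimensional and spanned by the class of $p$. We use this basis to identify it with $\Q_\ell$. For $s\in S$ we obtain three linear forms:
$$
\ord_s\colon V\to\Q_\ell,\qquad\partial_s\colon W\to\Q_\ell,\qquad\val_s\colon\ker(\ord_s)\to\Q_\ell .
$$
The first two are the residues at the image $\sigma$ of $s$ at a sufficiently deep level. For the third, a class without residue extends uniquely across $D_\sigma$, and we restrict it to $D_\sigma$. Thus $\val_s(e)=1$. On $V_L$, the forms $\ord_s$ and $\val_s$ depend only on the image $\sigma\in\Sigma_L$ of $s$, and we also denote them by $\ord_\sigma$ and $\val_\sigma$.

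The localization sequence is linear over the cohomology of $\cU_H\cup D_\sigma$. With the appropriate choice of sign for $\partial_s$, this gives
\begin{equation}\label{eq:symbol}
\partial_s(f\cup g)=\val_s(f)\ord_s(g)\qquad\text{whenever }\ord_s(f)=0 .
\end{equation}
Since $\ell\neq p$, we have $H^*(G_L,\Q_\ell(2))=0$, $H^0(G_L,\Q_\ell(1))=0$ and $H^1(G_L,\Q_\ell(1))=\Q_\ell e$. So $H^1(H,\Q_\ell(1))=\Q_\ell e$ and $H^2(H,\Q_\ell(2))=0$, and Proposition \ref{prop:gysin} yields
\begin{equation}\label{eq:inj}
\bigcap_{s\in S}\ker(\ord_s)=\Q_\ell e,\qquad\bigcap_{s\in S}\ker(\partial_s)=0 .
\end{equation}

The next lemma shows that the vanishing of a cup product can be read off from $\Pi_3$.

\begin{Lemma}\label{lem:group}
Let $\Pi_{3,H}\subset\Pi_3$ be the preimage of a level $H$. Then $H^1(\Pi_{3,H},\Lambda(1))=H^1(\cU_H,\Lambda(1))$. The cup product of two such classes vanishes on $\cU_H$ if and only if it vanishes in $H^2(\Pi_{3,H},\Lambda(2))$.
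\end{Lemma}

\begin{proof}
Put $\mathcal G=\pi_1(\cU_H)$ and $R_n=\ker(\mathcal G\to\Pi_n)$. On $R_1$, a cocycle with values in $\Lambda(1)$ is a homomorphism to an abelian $\ell$-group. So every class in $H^1$ comes from $\mathcal G/R_2$. This proves the first claim, and it shows that a cup product comes from a class $\omega\in H^2(\mathcal G/R_2,\Lambda(2))$.

If $\omega$ vanishes on $\cU_H$, then it vanishes on $\mathcal G$. It is therefore the transgression of a $\mathcal G$-equivariant homomorphism $R_2\to\Lambda(2)$. Such a homomorphism factors through $\Delta_2$, and then through $\Delta_2/\Delta_3$ because $\Delta$ acts trivially on $\Lambda(2)$. Hence $\omega$ already vanishes on $\mathcal G/R_3$. The converse is clear.
\end{proof}

\subsection{Distances and Kummer classes}\label{ss:kummer}

\subsubsection{Reminders on the curve}

We recall some facts from \cite[Chapters 1 and 2]{FF}. Let $L$ have uniformizer $\pi$ and residue field $\F_q\subset F$. Then $X_L=Y_L/\varphi_L^\Z$, where $Y_L$ is an open subset of the adic spectrum of $A_L=W_{\cO_L}(\cO_F)$. Fix a valuation $v_F$ on $F$ with value group $\Q$. The \emph{radius} $r(y)\in\Q_{>0}$ of a classical point $y\in Y_L$ is defined by $v([a](y))=r(y)v_F(a)$. The ideal of $y$ in $A_L$ is generated by an element $\xi_y=\pi-[a_y]$, and also by any other primitive element of degree $1$ that it contains. The Gauss valuations
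$$
w_r\Bigl(\sum[a_i]\pi^i\Bigr)=\min_i\bigl(rv_F(a_i)+iv(\pi)\bigr)
$$
satisfy $w_r\circ\varphi_L=w_{qr}$. Let $I$ be a compact interval with rational end points. The ring $B_I$ of functions on the annulus $r\in I$ is a principal ideal domain, whose primes are the $\xi_y$ with $r(y)\in I$. For $0\neq u\in B_I$, the function $r\mapsto w_r(u)$ is concave on $I$, and $v(u(y))\ge w_{r(y)}(u)$.

A \emph{circle} of $X_L$ is the set of classical points admitting a lift of a given radius. For $\rho\neq\sigma$ on the same circle, choose lifts $y,z$ of equal radius and put $d(\rho,\sigma)=v(\xi_z(y))>0$. For points on different circles put $d(\rho,\sigma)=0$. This function is symmetric and satisfies
$$
d(\rho,\tau)\ge\min\bigl(d(\rho,\sigma),d(\sigma,\tau)\bigr)
$$
by \cite[\S2.3]{FF}. Two points are close when $d$ is large.

\begin{Lemma}\label{lem:distance}
Let $N/L$ be a finite Galois extension, let $\pi_N$ be a uniformizer of $N$, and let $\sigma$ be a classical point of $X_N$.
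\begin{enumerate}
\item[(a)] An element $\gamma\ne1$ of the inertia group preserves $d$ and each circle, and $d(\sigma,\gamma\sigma)=v(\gamma\pi_N-\pi_N)$.
\item[(b)] Suppose that $N/L$ is totally ramified. Then the preimage of a circle of $X_L$ is a circle. If $\rho\in X_N$ and $\sigma$ have distinct images $\bar\rho,\bar\sigma$ in $X_L$, then $d(\bar\rho,\bar\sigma)=\sum_{\gamma\in\Gal(N/L)}d(\rho,\gamma\sigma)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The inertia group acts on $A_N$ fixing the Teichm\"uller elements, so it preserves radii and $d$. If $\pi_N-[a]$ defines a lift of $\sigma$, then $\gamma\pi_N-[a]$ defines a lift of $\gamma\sigma$. Evaluating the second element at the first point gives (a).

For (b), the map $Y_N\to Y_L$ preserves radii and Frobenius. The product $\prod_\gamma([a]-\gamma\pi_N)$ is the value at $[a]$ of an Eisenstein polynomial over $\cO_L$. So it is a primitive element of degree $1$ in $A_L$ vanishing at the lift of $\bar\sigma$. Evaluating it at the lift of $\rho$ gives the formula when $\rho$ and $\sigma$ lie on the same circle. Otherwise both sides are zero.
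\end{proof}

\begin{Lemma}\label{lem:valuation}
Let $f$ be a rational function on $X_L$ whose divisor $\sum n_\sigma[\sigma]$ is supported on one circle. There is $w(f)\in\Q$ such that
$$
v(f(\rho))=w(f)+\sum_\sigma n_\sigma\,d(\rho,\sigma)
$$
for every classical point $\rho$ outside the support.
\end{Lemma}

\begin{proof}
Choose $I=[r_1,qr_1]$ containing a radius of the circle in its interior, and let $y_\sigma$ be the lift of $\sigma$ of this radius. Then $f=u\prod\xi_{y_\sigma}^{n_\sigma}$ with $u\in B_I^\times$. Applying the reminders to $u$ and $u^{-1}$, we see that $w_r(u)$ is affine in $r$ and that $v(u(y))=w_{r(y)}(u)$.

Now $\sum n_\sigma=0$, and $w_r(\xi_{y_\sigma})$ does not depend on $\sigma$. Hence $w_r(u)=w_r(f)$. As $f$ is invariant under Frobenius, this affine function takes the same value at both ends of $I$. So it is a constant $w(f)$. This proves the formula for $\rho$ on the circle. If a lift $y$ of $\rho$ has a different radius, then $v(\xi_{y_\sigma}(y))=w_{r(y)}(\xi_{y_\sigma})$ does not depend on $\sigma$, and $v(f(\rho))=w(f)$.
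\end{proof}

Since $w(f)$ is the valuation of $f$ at any point off the circle, it is additive in $f$ and unchanged by totally ramified extension of $L$.

\subsubsection{Kummer classes}

\begin{Proposition}\label{prop:kummer}
There is a homomorphism $\kappa$ from the group of non-zero rational functions on $X_L$ with divisor supported in $\Sigma_L$ to $V_L$. It is compatible with extension of $L$ and satisfies
$$
\ord_\sigma\kappa(f)=\ord_\sigma(f),\qquad\val_\sigma\kappa(f)=v(f(\sigma))\quad\text{if }\ord_\sigma(f)=0 .
$$
The forms $\ord_\sigma$ identify $V_L/\Q_\ell e$ with the space of divisors of degree zero in $\Q_\ell[\Sigma_L]$.
\end{Proposition}

\begin{proof}
Let $H=G_M\times G_L$ be a level. As $G_M$ fixes the divisor of $f$, we have $g(f)=c(g)f$ for a character $c\colon G_M\to L^\times$. It is continuous because $G_M$ acts continuously on the rings $B_I$. After enlarging $M$, it takes values in the group of principal units, which is uniquely $\ell$-divisible. We let $G_M$ act on the torsor $T^{\ell^k}=f$ by $g(T)=c(g)^{1/\ell^k}T$. This action is continuous, so the torsor descends to $\cU_H$. As $k$ varies we obtain a class $\kappa(f)\in H^1(\cU_H,\Z_\ell(1))$, additive in $f$. Its residues are given by Proposition \ref{prop:gysin}.

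If $\ord_\sigma(f)=0$, the same construction works across $\sigma$. After replacing $f$ by a power, we may write $f(\sigma)=p^mu$ with $m\in\Z$ and $u$ a principal unit of $C_\sigma$. Then $g(u)=c(g)u$. Let $u^{1/\ell^k}$ be the root which is a principal unit. On the fibre at $\sigma$, the element $T/u^{1/\ell^k}$ is a $G_M$-invariant $\ell^k$-th root of $p^m$. Hence $\val_\sigma\kappa(f)=m$.

For the last assertion, the map is injective by \eqref{eq:inj} and lands in degree zero by Proposition \ref{prop:gysin}. It is surjective because every divisor of degree zero is principal.
\end{proof}

\subsection{The cup product detects the punctures}\label{ss:cup}

Objects attached to a second punctured curve $\cU'$ are marked with a prime.

\begin{Proposition}\label{prop:transport}
Let $\Phi\colon V\to V'$ be a linear isomorphism with $\Phi(e)=e'$, such that $f\cup g=0$ if and only if $\Phi f\cup\Phi g=0$. Then there is a unique bijection $\beta\colon S\to S'$ with
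$$
\Phi(\ker\ord_s)=\ker\ord_{\beta(s)}\qquad\text{for all }s\in S.
$$
Moreover, $\val_{\beta(s)}(\Phi f)=\val_s(f)$ for all $f\in\ker\ord_s$.
\end{Proposition}

For the proof we attach a configuration of lines to the cup product.

\begin{Definition}
Let $V_0\subset V$ be a finite-dimensional subspace containing $e$. A \emph{root} of $V_0$ is a linear form $\theta\in V_0^*$ with $\theta(e)=1$ for which there exists $g\in V-\Q_\ell e$ such that $f\cup g=0$ for all $f\in\ker\theta$. For $s\in S$ we put
$$
\cL_s(V_0)=\{\theta\in V_0^*\ :\ \theta=\val_s\text{ on }V_0\cap\ker\ord_s\}.
$$
\end{Definition}

The set $\cL_s(V_0)$ is a point if $\ord_s$ vanishes on $V_0$. Otherwise it is an affine line with direction $\ord_s$. Since $V_0$ lies in some $V_L$, this set is a locally constant function of $s$. In particular only finitely many such sets occur.

\begin{Lemma}\label{lem:roots}
\begin{enumerate}
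\item[(a)] Every root of $V_0$ lies in some $\cL_s(V_0)$.
\item[(b)] If $\cL_s(V_0)$ is a line, it contains infinitely many roots.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $\ord_s(g)\neq0$, define a linear form on $V$ by
$$
\theta_{s,g}(f)=\partial_s(f\cup g)/\ord_s(g).
$$
By \eqref{eq:symbol} it agrees with $\val_s$ on $\ker\ord_s$. It vanishes on $g$ because the cup product is alternating.

(a) Let $\theta$ be a root, with $g$ as in the definition. By \eqref{eq:inj} there is $s$ with $\ord_s(g)\ne0$. The form $\theta_{s,g}$ vanishes on $\ker\theta$ and sends $e$ to $1$. So it restricts to $\theta$, and $\theta\in\cL_s(V_0)$.

(b) Roots restrict to roots. We may therefore assume that $V_0=V_L$, with $L/E$ Galois and ramified. Let $\bar\sigma\in\Sigma_L$ be the image of $s$. Choose a different point $\bar\sigma_1\in\Sigma_L$ on the same circle, and a function $f_0$ with divisor $[\bar\sigma]-[\bar\sigma_1]$.

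Let $N/L$ be a totally ramified Galois extension, and let $\delta$ be the valuation of its different. Lubin--Tate extensions show that $\delta$ can be made arbitrarily large. We assume that $\delta>d(\bar\rho,\bar\sigma)$ for all $\bar\rho\in\Sigma_L-\{\bar\sigma\}$. Choose $\sigma\in\Sigma_N$ above $\bar\sigma$. By Lemma \ref{lem:distance}(a),
$$
\delta=\sum_{1\ne\gamma\in\Gal(N/L)}d(\sigma,\gamma\sigma).
$$

\emph{Step 1: the nearest puncture is a conjugate.} Let $\tau\in\Sigma_N-\{\sigma\}$ maximize $d(\sigma,\tau)$. Suppose that its image $\bar\tau$ differs from $\bar\sigma$. The ultrametric inequality and the maximality give $d(\tau,\gamma\sigma)\ge d(\sigma,\gamma\sigma)$ for all $\gamma\neq1$. Lemma \ref{lem:distance}(b) then gives $d(\bar\tau,\bar\sigma)\ge\delta$, a contradiction. So $\tau$ is conjugate to $\sigma$ over $L$.

\emph{Step 2: a class supported at two punctures.} Let $\rho\in\Sigma_N-\{\sigma,\tau\}$. We have $d(\rho,\sigma)\le d(\sigma,\tau)$. Since $\tau$ is conjugate to $\sigma$, we also have $d(\rho,\tau)\le d(\sigma,\tau)$. The ultrametric inequality now forces $d(\rho,\sigma)=d(\rho,\tau)$. Let $h$ be a function on $X_N$ with divisor $[\sigma]-[\tau]$, and put $g=\kappa(h)-w(h)e$. By Lemma \ref{lem:valuation},
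$$
\ord_\rho(g)=0\quad\text{and}\quad\val_\rho(g)=0\qquad\text{for }\rho\in\Sigma_N-\{\sigma,\tau\}.
$$
By \eqref{eq:symbol}, a product $f\cup g$ can therefore have residues only at $\sigma$ and $\tau$.

\emph{Step 3: the two residues impose the same condition.} The forms $\theta_{\sigma,g}$ and $\theta_{\tau,g}$ both restrict to $\val_{\bar\sigma}$ on the hyperplane $V_L\cap\ker\ord_{\bar\sigma}$. We compare them on $\kappa(f_0)$. As they vanish on $g$, we have
$$
\theta_{\sigma,g}(\kappa(f_0))=\val_\sigma(\kappa(f_0)-g),\qquad\theta_{\tau,g}(\kappa(f_0))=\val_\tau(\kappa(f_0)+g).
$$
Apply Lemma \ref{lem:valuation} on $X_N$ to $f_0/h$ at $\sigma$, and to $f_0h$ at $\tau$. In each case the remaining zeros of $f_0$ contribute $\delta$, the poles of $f_0$ contribute $-d(\bar\sigma,\bar\sigma_1)$ by Lemma \ref{lem:distance}(b), and $h^{\mp1}$ contributes $d(\sigma,\tau)$. So both values equal
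\begin{equation}\label{eq:rootvalue}
w(f_0)+\delta-d(\bar\sigma,\bar\sigma_1)+d(\sigma,\tau).
\end{equation}
Thus the two forms have a common restriction $\theta\in\cL_s(V_L)$. For $f\in\ker\theta$, all residues of $f\cup g$ vanish, so $f\cup g=0$ by \eqref{eq:inj}. Hence $\theta$ is a root. The rational number \eqref{eq:rootvalue} tends to $+\infty$ with $\delta$, so we obtain infinitely many roots.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:transport}]
Fix $s\in S$, and consider the finite-dimensional subspaces $V_0\ni e$ on which $\ord_s$ is non-zero. Let $T(V_0)$ be the set of $s'\in S'$ such that $\Phi$ identifies $\cL_{s'}(\Phi V_0)$ with $\cL_s(V_0)$. This set is closed, and it shrinks as $V_0$ grows.

It is also non-empty. Indeed, $\Phi$ matches the roots of $V_0$ with those of $\Phi V_0$. By Lemma \ref{lem:roots}, one of the finitely many sets $\cL_{s'}(\Phi V_0)$ meets the line $\cL_s(V_0)$ in infinitely many points, and is therefore equal to it.

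By compactness, some $s'$ lies in all the $T(V_0)$. It satisfies $\Phi(\ker\ord_s)=\ker\ord_{s'}$, and $\val_{s'}\circ\Phi=\val_s$. By Proposition \ref{prop:kummer}, distinct points of $S'$ give distinct hyperplanes $\ker\ord_{s'}$, so $s'$ is unique. Put $\beta(s)=s'$. The same construction for $\Phi^{-1}$ gives the inverse of $\beta$.
\end{proof}

\section{Some results on isomorphisms between fundamental groups}\label{s:iso}

\subsection{Statement and first reduction}\label{ss:reduction}

Our first goal is the following statement.

\begin{Proposition}\label{prop:geometric}
Let $\alpha\colon\Pi_3\to\Pi_3'$ be an isomorphism lying over a product $\alpha_K\times\alpha_E$ of isomorphisms $G_K\to G_{K'}$ and $G_E\to G_{E'}$. Then, up to an inner automorphism, $\alpha_K\times\alpha_E$ is induced by an element of $\Isom(\cU,\cU')$.
\end{Proposition}

Up to transposition, the hypothesis on $\alpha$ is automatic:

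\begin{Lemma}\label{lem:reduction}
The subgroup $\Delta/\Delta_n$ is the largest closed normal pro-$\ell$ subgroup of $\Pi_n$. Every isomorphism $\Gamma\to\Gamma'$ either preserves or exchanges the two factors, and in the second case $K$ is $p$-adic.
\end{Lemma}

\begin{proof}
Let $G$ be the absolute Galois group of a local field of residue characteristic $p$, and let $P$ be its wild inertia group. Recall that $P$ is the largest closed normal pro-$p$ subgroup of $G$, and that it is free pro-$p$.

The centralizer of $P$ is trivial. Indeed, let $M$ be a finite Galois extension of the local field. The image of $P\cap G_M$ in $G_M^{\mathrm{ab}}$ is $1+\mathfrak m_M$. An element centralizing $P$ fixes this group, and hence fixes $M$. A normal pro-$\ell$ subgroup of $G$ commutes with $P$, so it is trivial. This proves the first claim.

Next suppose that $G=A\times B$. Then $P=(P\cap A)\times(P\cap B)$. As $P$ contains no copy of $\Z_p^2$, it lies in one factor, and the other factor centralizes $P$ and is trivial. Thus $G$ is directly indecomposable and has trivial centre.

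Given an isomorphism $\Gamma\to\Gamma'$, the images of $G_K$ and $G_E$ in a factor of $\Gamma'$ commute and generate that factor. By the above, one of them is trivial. So the factors are preserved or exchanged. Finally, $H^1(G_K,\F_p)$ is finite exactly when $K$ is $p$-adic.
\end{proof}

Let $\alpha$ be as in Proposition \ref{prop:geometric}. The isomorphism $\alpha_E$ preserves the inertia group \cite[\S1]{Moc97} and the wild inertia group. It also preserves $\chi$, which describes the action on the maximal pro-$\ell$ quotient of inertia. By Lemma \ref{lem:group}, $\alpha$ induces an isomorphism $\Phi\colon V\to V'$ which is equivariant for $\alpha_K\times\alpha_E$ and preserves the vanishing of cup products in both directions.

The line $\Q_\ell e$ is the kernel of restriction to $\Delta$, so we may rescale $\Phi$ to achieve $\Phi(e)=e'$. Proposition \ref{prop:transport} now gives a bijection $\beta\colon S\to S'$. By its uniqueness, $\beta$ is equivariant:
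\begin{equation}\label{eq:equivariant}
\beta(gsh^{-1})=\alpha_K(g)\,\beta(s)\,\alpha_E(h)^{-1}.
\end{equation}

\subsection{The ramification filtration}\label{ss:ram}

Let $L/E$ be finite Galois with group $Q$ and lower ramification groups $Q_j$, and let $\pi$ be a uniformizer of $L$. For $1\ne\gamma\in Q_1$, let $j(\gamma)\ge1$ be the largest integer $j$ with $\gamma\in Q_j$. Thus $v(\gamma\pi-\pi)=(j(\gamma)+1)v(\pi)$.

We call $L$ \emph{large} if $[Q_0:Q_1]\ge3$ and if there is an intermediate field $T$, tamely ramified over $E$, such that $L/T$ is a $p$-extension containing all cyclic extensions of $T$ of degree $p$. Large extensions are cofinal. They correspond to large extensions under $\alpha_E$.

For large $L$, the minimum of $j$ is $1$. Indeed, $1+\pi_T$ does not lie in $(1+\mathfrak m_T^2)T^{\times p}$. By class field theory, some cyclic extension of $T$ of degree $p$ has its upper break at $1$. So $1$ is an upper break of $\Gal(L/T)$. The inertia group of $L/T$ is $Q_1$, and its first upper break equals its first lower break, which is $\min j$.

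\begin{Lemma}\label{lem:filtration}
The isomorphism $\alpha_E$ respects the ramification filtrations in the upper numbering.
\end{Lemma}

\begin{proof}
Let $L$ be large and let $L'/E'$ correspond to it. Write $\gamma\mapsto\gamma'$ for the isomorphism $Q\to Q'$, and $\sigma\mapsto\sigma'$ for the equivariant bijection $\Sigma_L\to\Sigma'_{L'}$ induced by $\beta$.

Fix $\sigma\in\Sigma_L$, and choose $\eta,\zeta\in Q_0$ such that $1,\eta,\zeta$ are distinct modulo $Q_1$. Let $f$ be a function with divisor $[\sigma]-[\eta\sigma]$. By Lemma \ref{lem:distance}(a), we have $d(\gamma_1\sigma,\gamma_2\sigma)=v(\pi)$ whenever $\gamma_1,\gamma_2\in Q_0$ are distinct modulo $Q_1$. Lemma \ref{lem:valuation} and Proposition \ref{prop:kummer} therefore give, for $1\neq\gamma\in Q_1$,
\begin{equation}\label{eq:break}
\val_{\gamma\sigma}\kappa(f)-\val_{\zeta\sigma}\kappa(f)=d(\gamma\sigma,\sigma)-v(\pi)=j(\gamma)\,v(\pi).
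\end{equation}

The class $\Phi\kappa(f)\in V'_{L'}$ has non-zero residues exactly at $\sigma'$ and $\eta'\sigma'$. So it is congruent to $c\,\kappa(f')$ modulo $\Q_\ell e'$, where $c\in\Q_\ell^\times$ and $f'$ has divisor $[\sigma']-[\eta'\sigma']$. Since $\Phi$ preserves the forms $\val$, comparing \eqref{eq:break} with its analogue on $\cU'$ yields
$$
j(\gamma)\,v(\pi)=c\,j(\gamma')\,v(\pi').
$$
Thus the functions $j(\gamma)$ and $j(\gamma')$ are proportional. Both have minimum $1$, so they are equal. Hence $Q\to Q'$ respects the lower numbering, and therefore the upper numbering. We conclude by passing to the limit over large $L$.
\end{proof}

By Theorem \ref{thm:moch}, $\alpha_E$ is conjugation by an element $b\in G_{\Q_p}$ with $b(E)=E'$.

\subsection{The base field}\label{ss:base}

\begin{Lemma}\label{lem:centralizer}
A continuous automorphism $a$ of $F$ which commutes with an open subgroup of $G_K$ is an integer power of Frobenius.
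\end{Lemma}

\begin{proof}
An open subgroup $G_M$ contains the absolute Galois group of a subfield $F_0\simeq\F_q(\!(t^{1/p^\infty})\!)$ whose algebraic closure is dense in $F$. One takes $\widehat M^{\perf}$ in characteristic $p$, and the tilt of the completion of $M(\pi_M^{1/p^\infty})$ in characteristic $0$. Every finite extension $F_1$ of $F_0$ has the same form, and we again write $t$ for its variable. By the Ax--Sen--Tate theorem, $a$ preserves $F_1$. Moreover, $a$ acts trivially on $F_1/\wp(F_1)=\Hom(G_{F_1},\F_p)$, where $\wp(x)=x^p-x$.

If $\sum c_it^i$ lies in the image of $\wp$, then for every $i<0$ the finite sum $\sum_{j\in\Z}(c_{p^ji})^{1/p^j}$ telescopes to zero. We apply this, over the unramified extensions of $F_1$, to the elements
$$
a(\lambda y)-\lambda y,\qquad y\in F_1,\ \lambda\in\overline{\F}_p^\times .
$$
For $y=t^{-1}$ and $i=-1$, it expresses the character $\lambda\mapsto\lambda$ as a linear combination of the characters $\lambda\mapsto a(\lambda)^{1/p^j}$. By linear independence of characters, it is one of them. After composing $a$ with a power of Frobenius, we may thus assume that $a$ fixes $\overline{\F}_p$.

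For general $y\in F_1$, write $a(y)-y=\sum c_it^i$. We get $\sum_j(\lambda c_{p^ji})^{1/p^j}=0$ for all $\lambda$ and all $i<0$. By independence of characters again, $c_i=0$ for $i<0$. By density, $a(y)-y\in\cO_F$ for all $y\in F$. For fixed $y$, the identity
$$
z\,(a(y)-y)=(a(yz)-yz)-a(y)\,(a(z)-z)
$$
shows that the left-hand side stays bounded as $z$ runs through $F$. Hence $a(y)=y$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:geometric}]
For $s\in S$ put $a_s=\beta(s)\,b\,s^{-1}$. This is an isomorphism of topological fields $F\to F'$, defined up to Frobenius. Let $g$ lie in the open subgroup of $G_K$ that fixes $\Sigma$ pointwise. Then $gsh^{-1}=s$ in $S$ for some $h\in G_E$. As $g$ and $h$ are isometries, no power of Frobenius intervenes, and $h=s^{-1}gs$. In the same way, \eqref{eq:equivariant} gives
$$
\alpha_K(g)=\beta(s)\,bhb^{-1}\beta(s)^{-1}=a_s\,g\,a_s^{-1}.
$$
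By Lemma \ref{lem:centralizer}, the isomorphism $a=a_s$ is independent of $s$ up to Frobenius. Hence $S'=aSb^{-1}$. For arbitrary $g\in G_K$, the isometry $\alpha_K(g)^{-1}aga^{-1}$ centralizes an open normal subgroup of $G_{K'}$. So it is trivial, and $\alpha_K$ is conjugation by $a$.

It remains to show that, after composition with a power of Frobenius, $a$ is induced by an isomorphism of algebraic closures carrying $K$ to $K'$. The two fields have the same characteristic, since their Galois groups are isomorphic.

If they are $p$-adic, then $a$ carries $\infty$ to a point with finite orbit, that is, to $\infty$. So up to Frobenius, $a$ is the tilt of a continuous automorphism of $\C_p$. This automorphism conjugates $G_K$ to $G_{K'}$, and hence carries $K$ to $K'$.

In characteristic $p$, the map $a$ restricts to an isomorphism $\widehat K^{\perf}\to\widehat{K'}{}^{\perf}$ between the fixed fields. By a theorem of Kedlaya \cite[Thm.~1]{Ked}, the group of continuous $\F_q$-automorphisms of $\F_q[[t^{1/p^\infty}]]$ is the semidirect product of the group of those of $\F_q[[t]]$ and the group generated by $t\mapsto t^p$. So up to Frobenius, $a$ carries $K$ to $K'$.
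\end{proof}

\subsection{Rigidity}\label{ss:rigidity}

\begin{Proposition}\label{prop:rigid}
Let $3\le n\le\infty$. An automorphism of $\Pi_n$ which induces the identity on $\Gamma$ is conjugation by an element of $\Delta/\Delta_n$.
\end{Proposition}

\subsubsection{Preparations concerning group cohomology}

Put $\gr_m=\Delta_m/\Delta_{m+1}$ and $T_m=\Z_\ell[[S^m]](m)$. A homomorphism between free pro-$\ell$ groups is an isomorphism if it induces one on abelianizations. By Corollary \ref{cor:free}, $\Delta$ is therefore isomorphic to the inverse limit of the free pro-$\ell$ groups on the sets $\Sigma_L$, compatibly with the given description of $\Delta/\Delta_2$. By the theorem of Magnus and Witt, iterated commutators give a $\Gamma$-equivariant identification
$$
\gr_m=\varprojlim_L\Lie_m(\Z_\ell[\Sigma_L])(m)\subset T_m .
$$
Here $L$ runs through the finite Galois extensions of $E$, and $\Lie_m$ is the part of degree $m$ of the free Lie algebra. As a $\Z_\ell$-module, it is a direct summand of the $m$-th tensor power.

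\begin{Lemma}\label{lem:vanishing}
\begin{enumerate}
\item[(a)] For $m\ge2$, every continuous $\Gamma$-equivariant homomorphism $\gr_1\to\gr_m$ is zero.
\item[(b)] For $m\ge1$, we have $H^0(G_E,T_m)=H^1(G_E,T_m)=0$ and $H^1(\Gamma,\gr_m)=0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) The stabilizer $\Gamma_s$ of $s\in S$ contains the elements $(g,s^{-1}gs)$ for $g$ in an open subgroup of $G_K$. On these, $\chi$ is the cyclotomic character of $K$, so $\chi(\Gamma_s)$ is infinite. The group $\Gamma_s$ acts on the line spanned by $[s]$ in $\gr_1$ through $\chi$. An open subgroup of $\Gamma_s$ acts on the torsion-free module $\Lie_m(\Z_\ell[\Sigma_L])(m)$ through $\chi^m$. Hence $[s]$ maps to zero in this module for every $L$. The elements $[s]$ generate $\gr_1$ topologically.

(b) As a $G_E$-set, $S^m$ is isomorphic to $G_E\times Y$ for a profinite set $Y$ with trivial action. So $T_m$ is the inverse limit of the finite modules $\Lambda[\Gal(L/E)\times Y_j](m)$, where $Y_j$ runs through the finite quotients of $Y$. By Shapiro's lemma, their cohomology groups are finite sums of copies of $H^i(G_L,\Lambda(m))$, and the transition maps in $L$ are corestrictions. These groups are finite, so their limit is $H^i(G_E,T_m)$. By local duality, the corestrictions are dual to the restrictions on $H^{2-i}(G_L,\Lambda(1-m))$, which are eventually zero for $i\le1$. This proves the first assertion. Inflation--restriction then gives $H^1(\Gamma,T_m)=0$.

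The quotient $T_m/\gr_m$ is an inverse limit of torsion-free modules, on each of which an open subgroup of $\Gamma$ acts through $\chi^m$. So it has no non-zero invariants, and $H^1(\Gamma,\gr_m)$ injects into $H^1(\Gamma,T_m)=0$.
\end{proof}

\subsubsection{Proof of Proposition \ref{prop:rigid}}

Let $\alpha$ be such an automorphism. We first show that it acts trivially on $\gr_1$. The induced automorphism $\Phi$ of $V$ fixes $e$ without rescaling, because $e$ comes from $\Gamma$. In the proof of Proposition \ref{prop:geometric} we may take $b=1$. Then $a$ is a power of Frobenius, so $\beta$ is the identity.

Consequently $\Phi$ preserves each line in $V_L/\Q_\ell e$ spanned by a divisor $[\sigma]-[\tau]$. It therefore acts on $V_L/\Q_\ell e$ by a scalar. For large $L$ this scalar is $1$, since $\Phi$ preserves the non-zero numbers \eqref{eq:break}. So $\alpha$ fixes the restrictions of all Kummer classes to $\Delta$.

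By Corollary \ref{cor:free}, $\Hom(\Delta,\Z_\ell(1))$ is the module of continuous functions $S\to\Z_\ell$. The Kummer classes give the functions defined by divisors of degree zero on the sets $\Sigma_L$. These are dense: after an extension of degree $\ell^k$, any divisor becomes congruent modulo $\ell^k$ to one of degree zero. Hence $\alpha$ is the identity on $\gr_1$.

Now suppose that $\alpha$ induces the identity on $\Pi_m$ for some $1\le m<n$. This holds for $m=1$. The formula $c(x)=\alpha(x)x^{-1}$ defines a continuous cocycle $\Pi_{m+1}\to\gr_m$. Its restriction to $\Delta/\Delta_{m+1}$ is a $\Gamma$-equivariant homomorphism $\gr_1\to\gr_m$. This homomorphism is zero, by the preceding paragraph if $m=1$ and by Lemma \ref{lem:vanishing}(a) if $m\ge2$. So $c$ factors through $\Gamma$, and it is a coboundary by Lemma \ref{lem:vanishing}(b).

After conjugating by an element of $\Delta_m$, we may thus assume that $\alpha$ induces the identity on $\Pi_{m+1}$. For finite $n$ we conclude by induction. For $n=\infty$, the product of the conjugating elements converges, because $\bigcap_m\Delta_m=1$. \qed

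\subsection{Proof of the main results}\label{ss:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\alpha\colon\Pi_n\to\Pi_n'$ be an isomorphism. By Lemma \ref{lem:reduction}, it induces isomorphisms $\Pi_3\to\Pi_3'$ and $\Gamma\to\Gamma'$. After replacing $\cU$ by $\cU^t$ if necessary, we may assume that the factors of $\Gamma$ are preserved. By Proposition \ref{prop:geometric}, some element of $\Isom(\cU,\cU')$ induces the same outer isomorphism $\Gamma\to\Gamma'$. By Proposition \ref{prop:rigid}, it induces $\alpha$ up to an inner automorphism. This proves surjectivity.

For injectivity, note that the two sets on the left are distinguished by their effect on the factors of $\Gamma$. Moreover, by Lemma \ref{lem:centralizer} applied to $K$ and to $E$, an automorphism of a local field which induces an inner automorphism of its Galois group is the identity.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:braid} and \ref{cor:untilt}]
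We have $\cU_K^t=\cU_K$, and two isomorphisms $K\to K'$ carry the diagonal to the diagonal exactly when they are equal. This gives the bijection in Corollary \ref{cor:braid}(a). The group structure of $\Out(\Pi)$ can be read off in $\Out(\Gamma)$, into which it injects.

In (b), an isomorphism of fields gives a lift to the full fundamental groups, and such a lift induces one on $\Pi_3$. A lift to $\Pi_3$ forces $\alpha$ to come from an isomorphism of fields, by Proposition \ref{prop:geometric}.

For Corollary \ref{cor:untilt}, tilting identifies the topological isomorphisms $k\to k'$ with the isomorphisms $k^\flat\to k'^\flat$, taken up to Frobenius, which match the two punctures. By \cite[Thm.~1]{Ked}, these are exactly the elements of $\Isom(\cU^k,\cU^{k'})$.
\end{proof}

\subsection{What about other quotients of the fundamental group?}\label{ss:other}

Theorem \ref{thm:main} fails for $n=2$. This follows from the examples of \cite{Yam,JR} and the next statement.

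\begin{Proposition}\label{prop:sharp}
Let $K$ and $K'$ be $p$-adic fields, and let $\alpha\colon G_K\to G_{K'}$ be any isomorphism. Then $\alpha\times\alpha$ lifts to an isomorphism $\Pi_2(\cU_K)\to\Pi_2(\cU_{K'})$.
\end{Proposition}

\begin{proof}
Here $E=K$ and $S=G_K$, so $\Pi_2$ is an extension of $\Gamma$ by $T_1=\Z_\ell[[G_K]](1)$. By Lemma \ref{lem:vanishing}(b), the group $H^2(\Gamma,T_1)$ injects into
$$
H^2(G_E,T_1)=\varprojlim_LH^2(G_L,\Z_\ell(1))=\Z_\ell .
$$
Push the class of the extension forward along the augmentation $T_1\to\mu_\ell$. The result is the obstruction to finding a class in $H^1(\cU_K,\mu_\ell)$ with residue $1$ at the unique puncture. It is non-zero, because residues sum to zero. So the class of the extension is not divisible by $\ell$, and it generates $H^2(\Gamma,T_1)$. The same holds for $K'$.

Since $\alpha$ preserves $\chi$, it induces an equivariant isomorphism $T_1\to T_1'$. After multiplication by a unit of $\Z_\ell$, this isomorphism matches the two extension classes.
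\end{proof}

At the other extreme, consider an isomorphism $\pi_1(\cU)\to\pi_1(\cU')$ of the full fundamental groups which lies over an isomorphism $\Gamma\to\Gamma'$. It induces an isomorphism $\Pi\to\Pi'$, so the curves are isomorphic up to transposition. Our argument does not show that such an isomorphism is determined by its effect on $\Gamma$, and we leave the following open.

\begin{Question}
Does Theorem \ref{thm:main} remain true with $\pi_1(\cU)$ in place of $\Pi_n$? Does it remain true for $\ell=p$?
\end{Question}

\end{document}
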